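\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\FF{\mathbb{F}}
\def\FP{\mathrm{FP}}
\def\eps{\varepsilon}
\DeclareMathOperator{\cd}{cd}

\title{Infinite torsion groups of type $\FP_\infty$ over every field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent We construct infinite torsion groups which are of type $\FP_\infty$ over every field. They are simple, all of their proper subgroups are finite, and they can be chosen to be of type $\FP$ and dimension two over the rationals. They arise as quotients of a hyperbolic group by a rationally acyclic normal subgroup. To build this subgroup we use randomly coloured surfaces to cancel, one at a time, the homology classes of the relations we impose.
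\end{abstract}

\maketitle

\section{Introduction}
Burnside asked whether a finitely generated torsion group must be finite. Since Golod's counterexample it has been natural to ask whether some stronger finiteness condition would suffice. Homological algebra supplies a hierarchy of candidates. A group $G$ is of type $\FP_n$ over a ring $k$ if the trivial $kG$-module has a projective resolution which is finitely generated up to degree $n$, and of type $\FP$ if it has a finite resolution by finitely generated projectives. Type $\FP_1$ is just finite generation. At the top of the hierarchy one finds the homological Burnside problem: can an infinite torsion group be of type $\FP_\infty$, or even $\FP$, over $k$?

The familiar examples tend to fail already in degree two. The relation module of a free Burnside group of large odd exponent is an infinite direct sum of permutation modules \cite{Ol91}, so these groups are not of type $\FP_2$ over any field, and the Schur multiplier of Grigorchuk's group is infinitely generated \cite{Gri}. On the other hand there are now many ways of producing groups of type $\FP_\infty$, from the Morse theory of Bestvina and Brady \cite{BB}, through the work of Leary \cite{Le} and Brown and Leary \cite{BL}, to the recent embedding theorems of \cite{BM,OAI}. These depend on free abelian subgroups or HNN extensions, and so on elements of infinite order. We know of no earlier infinite torsion group which is of type $\FP_\infty$ over even one field.

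Our aim is to solve the problem over all fields at once.

\begin{thm*}[\ref{thm_main}]
Every torsion-free non-elementary hyperbolic group $\Lambda$ has an infinite simple quotient $G$ such that:
\begin{itemize}
\item[$(1)$] $G$ is a torsion group, and all of its proper subgroups are finite;
\item[$(2)$] $G$ is of type $\FP_\infty$ over every field;
\item[$(3)$] $G$ is of type $\FP$ over $\QQ$, and $\cd_\QQ G\leq \max(2,\cd\Lambda)$.
\end{itemize}
\end{thm*}

We do not settle the problem over $\ZZ$. Our groups have finite subgroups of unbounded order and finite rational cohomological dimension, so by a result of Kropholler \cite{Kr} they are not of type $\FP_\infty$ over $\ZZ$.

As in \cite{Le,BL}, the finiteness properties come from dividing a well behaved group by a subgroup with very little homology. In our case this homology can be computed exactly.

\begin{thm*}[\ref{thm_kernel}]
One can take $G=H_0/K$ where $H_0$ is hyperbolic, $H_q(K;\ZZ)=0$ for $q\geq2$, and
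\begin{displaymath}
H_1(K;\ZZ)\cong\bigoplus_{p}\ZZ G\otimes_{\ZZ C_p}\big(\ZZ[\zeta_p,1/p]/\ZZ[\zeta_p]\big).
\end{displaymath}
Here $p$ runs through a set of primes and $C_p\leq G$ is cyclic of order $p$.
\end{thm*}

The group $G$ is a limit of hyperbolic groups in the manner of Olshanskii \cite{Ol93}, and we follow its homology along the way much as in \cite{PS,FS}. Each relation one imposes contributes a new summand to $H_1(K)$. The main work, Theorem~\ref{thm_surface}, is to show that any relation bounds a surface which can itself be killed by small cancellation. Killing it cancels the old class at the price of finitely many new ones, which are cancelled in their turn. The surfaces are mapped at random to a complex modelled on Bourdon's buildings \cite{Bo}. The idea of controlling a random labelling by a spectral gap is due to Gromov \cite{Gr} (see also \cite{AD}), who applied it to graphs.

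Section~\ref{sec_prelims} recalls the small cancellation theory we need. In Section~\ref{sec_complex} we construct $H_0$, in Section~\ref{sec_surfaces} we construct the surfaces, and in Section~\ref{sec_kernel} we prove the two theorems above. The spectral estimate is proved in an appendix.

\section{Preliminaries}\label{sec_prelims}
Unless coefficients are indicated, homology is integral. We use the basic theory of hyperbolic groups freely, in particular the Morse lemma and the local-to-global principle for quasi-geodesics \cite{CDP}. A group is \emph{elementary} if it is virtually cyclic, and a \emph{surface group} is the fundamental group of a closed orientable hyperbolic surface.

\subsection{Fillings}
Let $H$ act properly and cocompactly by isometries on a proper geodesic space $Z$. Consider finitely many triples $(A_j,E_j,Y_j)$, where $Y_j\subseteq Z$, the stabiliser $E_j$ of $Y_j$ is a free group or a surface group acting cocompactly on $Y_j$, and $A_j$ is a normal subgroup of odd index in $E_j$. We index the translates of the $Y_j$ by $\coprod_j H/E_j$.

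\begin{thm}[\cite{DG}, \cite{Co}, {\cite[\S\S5--6]{DGO}}]\label{thm_sc}
There is an absolute constant $\kappa$ with the following property. Suppose that for some $\theta>0$ and $\Delta\geq0$:
\begin{itemize}
\item[$(1)$] $Z$ is $\theta$-hyperbolic and the $Y_j$ are $\theta$-quasiconvex;
\item[$(2)$] the $100\theta$-neighbourhoods of distinct translates meet in diameter at most $\Delta$;
\item[$(3)$] non-trivial elements of the $A_j$ move every point by at least $\kappa(\theta+\Delta)$.
\end{itemize}
Let $N$ be the normal closure of the $A_j$. Then $\bar H=H/N$ is hyperbolic, each $E_j/A_j$ embeds in $\bar H$, and $N$ is a free product of conjugates of the $A_j$, with one factor for each $N$-orbit of translates.
\end{thm}

We call such a quotient a \emph{filling}. The kernel $N$ is torsion-free and for $q>0$ we have
\begin{equation}\label{eq_CL}
H_q(N)\cong\bigoplus_j\ZZ\bar H\otimes_{\ZZ[E_j/A_j]}H_q(A_j).
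\end{equation}
Every non-trivial finitely generated subgroup of $N$ has infinite abelianisation. So if $H$ has an infinite subgroup with Kazhdan's property (T) then $\bar H$ is infinite.

\begin{ex}\label{ex_deep}
If the $E_j$ form a malnormal family of quasiconvex free subgroups then we obtain a filling as soon as the $A_j$ avoid a certain finite set of non-trivial elements.
\end{ex}

\begin{ex}\label{ex_onto}
Suppose that the infinite elementary subgroups of $H$ are cyclic. Given finitely many non-elementary subgroups $L_j$ and elements $h_j$, there are $w_j\in h_jL_j$ for which $A_j=E_j=\langle w_j\rangle\cong\ZZ$ defines a filling. This is the construction of \cite[\S4]{Ol93}. One takes non-commuting $x_j,y_j\in L_j$, with $x_j$ of infinite order, and sets
\begin{displaymath}
w_j=h_jx_j^{m_j}y_jx_j^{m_j+1}y_j\cdots x_j^{2m_j}y_j,\qquad m_j=3^jm.
\end{displaymath}
The translation lengths have order $m^2$ while the overlaps are $O(m)$. Letting the $h_j$ run through generators of $H$, we can make finitely many given non-elementary subgroups surject onto $\bar H$.
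\end{ex}

\subsection{Finite subgroups}

\begin{defn}
A hyperbolic group $H$ is \emph{clean} if it has a finite list of subgroups $F_1,\ldots,F_s$ of odd order such that, in all sufficiently large degrees, restriction $H^*(H;M)\to\prod_i H^*(F_i;M)$ is an isomorphism for every module $M$.
\end{defn}

Torsion-free hyperbolic groups are clean, as are free products of two clean groups. By a theorem of Serre (see \cite{Hu}), each non-trivial finite subgroup of a clean group fixes exactly one point of $\coprod_i H/F_i$. It therefore has finite normaliser. As there are no involutions, the infinite elementary subgroups of $H$ are cyclic. In particular the centraliser of a non-trivial element is either infinite cyclic or of order at most $\max_i|F_i|$.

\begin{lem}\label{lem_clean}
A filling $\bar H$ of a clean group $H$ is clean, its list being that of $H$ together with the $E_j/A_j$. If the $E_j$ are free and the orders of the $E_j/A_j$ are invertible in a field $k$, then $\cd_k\bar H\leq\max(2,\cd_kH)$.
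\end{lem}
\begin{proof}
Form the homotopy pushout of $BH\leftarrow\coprod BE_j\rightarrow\coprod B(E_j/A_j)$. Its fundamental group is $\bar H$. Up to homotopy its universal cover is obtained from $BN$ by coning off the free factors of $N$, and so is contractible. Both statements now follow from the Mayer--Vietoris sequence, since the $F_i$ embed in $\bar H$.
\end{proof}

\section{A complex of hexagons with a spectral gap}\label{sec_complex}
For a finite set $P$ let $\Theta(P)$ be the graph with two vertices joined by edges $t_d$, for $d\in P$. Proposition~\ref{prop_gap} provides, for arbitrarily large $n$, a set $P$ of size at most $2n^2$, a system of \emph{lines} in $P$, and a bound $\eps=O(n^{-1/2})$. We fix $n$ so large that
\begin{equation}\label{eq_n}
48n^2+19\leq\eps^{-5}\quad\text{and}\quad 49e^{2C_0}\eps^{\eta/20}<1.
\end{equation}
Here $C_0$ and $\eta$ are positive absolute constants, determined in Section~\ref{sec_surfaces} without reference to $n$.

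The elements of $P\times\{0,1\}$ are the \emph{ordinary colours}, and the two copies of $P$ are the \emph{palettes}. Set
\begin{displaymath}
\mathcal A=(P\times\{0,1\})\sqcup\{\alpha_1,\alpha_2\}\quad\text{and}\quad\mathcal B=(P\times\{0,1\})\sqcup\{\beta\}.
\end{displaymath}
Let $X$ be the following $2$-complex. It has vertices $v_i$ for $i\in\ZZ/6$. It has edges $e_i^c$ from $v_i$ to $v_{i+1}$, where $c\in\mathcal A$ for odd $i$ and $c\in\mathcal B$ for even $i$. It has a face with boundary
\begin{displaymath}
e_1^ae_2^be_3^ae_4^be_5^ae_6^b
\end{displaymath}
for each $(a,b)\in\mathcal A\times\mathcal B$ other than $(\alpha_1,\beta)$ and $(\alpha_2,\beta)$. Put $\Gamma=\pi_1(X,v_4)$ and let $R_1,R_2\in\Gamma$ be the boundaries of the two missing faces.

We make each face a regular right-angled hyperbolic hexagon. The vertex links are simple bipartite graphs, so $X$ is locally CAT$(-1)$ and $\Gamma$ is a torsion-free hyperbolic group of dimension at most two. After collapsing a spanning tree we regard the edges as generators of $\Gamma$. There are at most $24n^2+9$ of them.

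We single out two kinds of embedded copies of $\Theta(P)$ in $X$. In both cases $i\in\ZZ/6$ is fixed and $d$ runs through one palette.
\begin{itemize}
\item[(I)] The union of the edges $e_i^d$.
\item[(II)] For ordinary colours $c,c'$ in different palettes, the union of the paths which run from the midpoint of $e_i^c$ straight across a face to the midpoint of $e_{i+3}^d$, and then straight across a face to the midpoint of $e_i^{c'}$.
\end{itemize}
We call their fundamental groups the \emph{theta subgroups} of $\Gamma$.

\begin{prop}\label{prop_H0}
Let $\Lambda$ be a torsion-free non-elementary hyperbolic group. There is an infinite clean quotient $H_0$ of $\Lambda$, with property {\rm(T)} and $\cd_\QQ H_0\leq\max(2,\cd\Lambda)$, and a homomorphism $\Gamma\to H_0$ such that:
\begin{itemize}
\item[$(1)$] $\langle R_1,R_2\rangle$ maps onto $H_0$;
\item[$(2)$] if $H$ is an infinite quotient of $H_0$ and $(t_d)_{d\in P}$ are the images in $H$ of the edges of a graph of type {\rm(I)} or {\rm(II)}, then $|P|^{-1}\sum_d t_d$ has norm at most $\eps$ on $\ell^2(H)$.
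\end{itemize}
\end{prop}
\begin{proof}
In each graph of type (I) or (II) consider the subgraphs $\Theta(l)$, where $l$ is a line. These are embedded and locally convex. Any two of them meet in a forest. Indeed, two lines share at most one point, and a line lies in a single palette and so cannot contain both $c$ and $c'$. Their fundamental groups therefore form a malnormal quasiconvex family. By Example~\ref{ex_deep} we can fill them using the covers supplied by Proposition~\ref{prop_gap}. This gives a clean group $V$.

The image in $V$ of a theta subgroup has property (T) by Proposition~\ref{prop_gap}. It contains conjugates of two different non-trivial members of the list of $V$, so it is infinite by Serre's theorem. Hence it is non-elementary.

Next map $\Gamma$ to the free group on $x_1,x_2,y$ by
\begin{displaymath}
e_1^{\alpha_j}\mapsto x_j,\quad e_3^{\alpha_j}\mapsto x_j^{-1},\quad e_2^\beta\mapsto y,\quad e_4^\beta\mapsto y^{-1},
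\end{displaymath}
sending all other edges to $1$. This map kills the theta subgroups, so it factors through $V$, and it sends $R_j$ to $y^{-1}x_jyx_j^{-1}$. Thus $\langle R_1,R_2\rangle$ has non-elementary image in $V$.

Now apply Example~\ref{ex_onto} to $V*\Lambda$ to obtain a filling $H_0$ onto which $\Lambda$, $\langle R_1,R_2\rangle$, and all the theta subgroups surject. It is infinite and has property (T), and Lemma~\ref{lem_clean} shows that it is clean and has the stated dimension. In (2) the theta subgroup surjects onto $H$, so it fixes no non-zero vector of $\ell^2(H)$ and Proposition~\ref{prop_gap} applies.
\end{proof}

\section{A surface subgroup for each relation}\label{sec_surfaces}
The goal of this section is Theorem~\ref{thm_surface}. We first construct the underlying surfaces and then colour them.

\subsection{Surfaces of exponential size}
Let $W=\langle s_1,\ldots,s_6\rangle$ be the reflection group of a regular right-angled hexagon, so that $s_i$ commutes with $s_{i\pm1}$. We identify $W$, with its word metric, with the set of chambers of the resulting tiling of the hyperbolic plane. The edge between $w$ and $ws_i$, and the wall containing it, have \emph{type} $i$. A gallery spells a word in the $s_i$, whose letters we call odd or even according to their type.

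An \emph{odd region} is a coset $w\langle s_1,s_3,s_5\rangle$ and an \emph{even region} is a coset $w\langle s_2,s_4,s_6\rangle$. Regions are convex, so a geodesic gallery meets each of them in an interval.

Give the wall between $w$ and $ws_i$ the \emph{label} $(i,\nu)$, where $\nu\in\ZZ/2$ is the number of occurrences of $s_{i+3}$ in $w$. This is well defined because the chambers along the wall form a coset of $\langle s_{i-1},s_i,s_{i+1}\rangle$. The walls passing through the interior of a region carry exactly three labels, one of each type of the appropriate parity. We call these the labels of the region.

For a set $J$ of labels and a gallery $\gamma$, let $\rho_J(\gamma)\in W$ be the product of those letters of $\gamma$ whose walls have labels in $J$. Commuting or cancelling adjacent letters does not change this product, so it depends only on the endpoints of $\gamma$. The subgroup $[W,W]$ preserves labels, and so $\rho_J$ induces a homomorphism $[W,W]\to W$.

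The Tits representation embeds $W$ in $\mathrm{GL}_6(\ZZ)$, and elements of length at most $T$ have entries bounded by $3^T$. Fix a positive integer $T$, write $\equiv$ for congruence modulo $3^{T+1}$, and set
\begin{displaymath}
\Pi=\{w\in[W,W]\;\vert\;\rho_J(w)\equiv1\text{ for all }J\}.
\end{displaymath}
Its index in $W$ is at most $e^{C_0T}$ for an absolute constant $C_0$. Since $[W,W]$ is torsion-free and preserves orientation, the quotient $S$ of the plane by $\Pi$ is a closed orientable surface. The regions of $S$ are the images of those of the plane. A gallery $\gamma$ closes up in $S$ if and only if $\rho_J(\gamma)\equiv1$ for all $J$, as these congruences force each type to occur an even number of times.

\begin{lem}\label{lem_embed}
Let $\gamma$ be a gallery of length at most $T$. If $\gamma$ closes up in $S$ then it is closed. If its endpoints lie in one region of $S$ then they lie in one region, of the same parity, of the plane.
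\end{lem}
\begin{proof}
Congruent elements of length at most $T$ are equal, which gives the first statement. For the second, suppose that the region is odd and close $\gamma$ up in $S$ by a gallery $a$ inside it. If $J$ is the set of all odd labels then $\gamma\equiv a^{-1}\equiv\rho_J(\gamma)$. Hence $\gamma=\rho_J(\gamma)$ lies in $\langle s_1,s_3,s_5\rangle$.
\end{proof}

\begin{lem}\label{lem_sep}
Let $\gamma$ and $\gamma'$ be galleries in $S$ of lengths $\ell$ and $\ell'$. Suppose that both meet each of two regions $U_1$ and $U_2$ which have at most one label in common. Then the distance between $\gamma$ and $\gamma'$ is at most $\ell+\ell'+1$.
\end{lem}
\begin{proof}
Form a closed gallery $ab$ in $S$, where $a$ runs in $U_1$ from $\gamma$ to $\gamma'$, and $b$ returns by way of $\gamma'$, $U_2$, and $\gamma$. Let $J_1$ be the set of labels of $U_1$. The part of $b$ in $U_2$ contributes letters of at most one type to $\rho_{J_1}(b)$. So $\rho_{J_1}(b)^{-1}$ is spelled by a gallery $\hat a$ in $U_1$, of length at most $\ell+\ell'+1$, which starts where $a$ does.

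Now let $J$ be any set of labels. Since $J_1$ contains only one label of each of its types,
\begin{displaymath}
\rho_J(\hat a)=\rho_{J\cap J_1}(b)^{-1}\equiv\rho_{J\cap J_1}(a)=\rho_J(a).
\end{displaymath}
Thus $a$ and $\hat a$ end at the same chamber of $S$.
\end{proof}

We say that a geodesic gallery makes a \emph{short visit} to a region if it enters the region, takes at most one step inside it, and then leaves.

\begin{lem}\label{lem_visit}
Let $\mathcal S$ be a set of regions, any two of which have at least two labels in common. Every geodesic gallery of length $8$ makes a short visit to a region outside $\mathcal S$.
\end{lem}
\begin{proof}
The members of $\mathcal S$ all have the same parity, say odd. If two odd letters of the gallery are separated by at most one even letter then it makes a short visit to an even region. Otherwise there are consecutive even letters $s_js_k$ among positions $3,\ldots,6$, and the visits to the odd regions just before $s_j$ and just after $s_k$ are both short. The labels of these two regions differ in types $j+3$ and $k+3$, and $j\neq k$, so at most one of them lies in $\mathcal S$.
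\end{proof}

\subsection{Random colourings}
For the rest of this section $H$ is an infinite clean quotient of $H_0$, with the word metric given by the edges of $X$, and $r$ is a word in $R_1^{\pm1},R_2^{\pm1}$ which is trivial in $H$. The letter $C$ denotes constants which may depend on $n$, $H$, and $r$, but not on $T$.

A \emph{colouring} assigns elements of $\mathcal A$ to the odd regions and elements of $\mathcal B$ to the even regions. An edge of type $i$ is interior to a unique region, and we send it to $e_i^c$ where $c$ is the colour of that region. This maps the $1$-skeleton to $X$. The map extends over every chamber except those coloured $(\alpha_j,\beta)$, which we call \emph{holes}.

\begin{lem}\label{lem_disc}
There is a disc $D$, made of chambers, and a colouring of the regions of its chambers, under which $\partial D$ maps to a conjugate of $r^{\pm1}$ in $\Gamma$.
\end{lem}
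\begin{proof}
Write $r=R_{j_1}^{\sigma_1}\cdots R_{j_m}^{\sigma_m}$ with $\sigma_k=\pm1$. The chambers of $\langle s_2,s_6\rangle$ form a strip along a wall of type $1$. Choose chambers $w_1,\ldots,w_m$ in order along the strip, with orientations $\sigma_1,\ldots,\sigma_m$, and put $D_k=w_ks_3s_4$. Then $D_k$ touches the strip in a single vertex, which maps to $v_4$. Its odd and even regions are separated from the strip by the walls of $w_k$ of types $4$ and $3$ respectively. If the $w_k$ are far apart then the half-planes cut off by these walls are disjoint for different $k$.

Colour the two regions of $D_k$ by $\alpha_{j_k}$ and $\beta$. Let $D$ be a large convex union of chambers containing this configuration, and give all of its other regions one ordinary colour $o$. The holes in $D$ are exactly the $D_k$. In their complement $\partial D$ is homotopic to the product of the loops $\partial D_k$, joined by arcs in the strip. These arcs map into the closed face $(o,o)$, which is a disc. So, numbering the $w_k$ in the appropriate direction, the product maps to $r$.
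\end{proof}

For large $T$, Lemma~\ref{lem_embed} shows that $D$ embeds in $S$ and that its regions remain distinct there. We call these regions \emph{prescribed} and keep their colours. We colour the other regions of $S$ independently and uniformly at random. An odd region through $w$ uses the palette numbered by the parity of the number of even letters in $w$, and symmetrically for even regions. Thus two random regions of the same parity which share an edge use different palettes.

There are no holes in $S$ outside $D$. Indeed, a hole lies in two prescribed regions with no common label. By Lemma~\ref{lem_sep} it is within distance $C$ of $D$, and then by Lemma~\ref{lem_embed} it is one of the $D_k$.

We therefore have a map $S\setminus\operatorname{int}D\to X$. Since $r$ is trivial in $H$, we can assign elements of $H$ to the interior edges of $D$, once and for all, so that the product around every chamber of $S$ is trivial. This gives a homomorphism $\phi\colon\Pi\to H$ and an equivariant map from the vertices of the plane to $H$. Let $f(w)$ be its value at the vertex of the chamber $w$ lying over $v_1$, and put $\omega(u,v)=f(u)^{-1}f(v)$. Then
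\begin{equation}\label{eq_lip}
|\omega(u,v)|\leq6\,d(u,v)+C\quad\text{if }d(u,v)\leq T.
\end{equation}

\begin{lem}\label{lem_prob}
Let $d(u,v)=\ell\leq T$, and let $\mathcal S$ be a set of regions of $S$, any two of which have at least two labels in common. Conditionally on the colours of the regions in $\mathcal S$, the element $\omega(u,v)$ takes any given value with probability at most $\eps^{\ell/8-C}$.
\end{lem}
\begin{proof}
Cut a geodesic gallery from $u$ to $v$ into blocks of length $8$. By Lemma~\ref{lem_embed} the regions it visits remain distinct in $S$. So it enters or leaves a prescribed region in at most $C$ blocks, and we discard these. In each remaining block use Lemma~\ref{lem_visit} to choose a short visit to a region outside $\mathcal S$. Condition on the colours of all regions except the chosen ones.

Compute $\omega(u,v)$ along a path following the gallery. The colour $d$ of a chosen region only affects the part of the path in that region, and no other chosen colour affects this part. There are three cases.
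\begin{itemize}
\item The visit spells $s_is_j$. Then $i\neq j$ have the same parity. Pushing the path onto the side $k$ between sides $i$ and $j$, we see that it contributes $g(e_k^d)^{\pm1}g'$, with $g$ and $g'$ independent of $d$.
\item The visit spells $s_is_ks_j$ and $s_k$ commutes with $s_i$ or $s_j$. Pushing the path across the corresponding vertex reduces us to the first case.
\item The visit spells $s_is_{i+3}s_i$. The middle letter passes between two random regions, whose colours $c$ and $c'$ lie in different palettes. Up to factors independent of $d$, the contribution is the edge $t_d$ of a graph of type (II).
\end{itemize}
Hence $\omega(u,v)=g_0\xi_1g_1\cdots\xi_mg_m$, where $m\geq\ell/8-C$, the $g_i$ are fixed, and the $\xi_i$ are independent. By Proposition~\ref{prop_H0} convolution with the law of each $\xi_i$ has norm at most $\eps$ on $\ell^2(H)$. The probability in question is a matrix coefficient of the product, so it is at most $\eps^m$.
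\end{proof}

\begin{thm}\label{thm_surface}
There is a surface subgroup $A\leq H$ such that $E=A$ defines a filling, and such that standard generators of $A$ have lifts $x_i,y_i\in\Gamma$ with $\prod_i[x_i,y_i]$ conjugate to $r^{\pm1}$.
\end{thm}
\begin{proof}
We show that for large $T$, and a suitable colouring, $\phi$ is injective and $A=\phi(\Pi)$ defines a filling. The lifts are then provided by the map $S\setminus\operatorname{int}D\to X$.

We will choose absolute constants $c_0,c_1,c_2,c_3$ in this order, and then a small absolute constant $\eta$. Put $\theta=\eta T$ and $\ell_i=\lceil8(10c_i+1)\theta\rceil$ for $i=1,2$. Implied constants below are absolute and independent of $\eta$. So we may assume that each of the finitely many lengths of size $O(\theta)$ which occur is less than $T$. For large $T$ we have $\theta\geq C$, and the Cayley graph of $H$ is $\theta$-hyperbolic. By (\ref{eq_n}) the ball $B(s)$ of radius $s$ in $H$ has at most $\eps^{-5s}$ elements.

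We claim that some colouring has the following three properties.
\begin{itemize}
\item[(a)] If $\theta\leq d(u,v)\leq T$ then $|\omega(u,v)|\geq d(u,v)/100$.
\item[(b)] Suppose that $d(u,v)=\ell_1$, that $d(u',v')=\ell'\leq T$, and that
\begin{displaymath}
\omega(u,v)\in B(c_1\theta)\,\omega(u',v')\,B(c_1\theta).
\end{displaymath}
Then $d(u,\pi u')\leq2(\ell_1+\ell')+1$ for some $\pi\in\Pi$.
\item[(c)] If $d(u,v)=\ell_2$ then $\omega(u,v)$ conjugates no non-trivial element of $B(c_2\theta)$ into $B(c_2\theta)$.
\end{itemize}
By Lemma~\ref{lem_prob}, with $\mathcal S$ empty, a given pair at distance $\ell$ violates (a) with probability at most $\eps^{\ell/8-\ell/20-C}\leq\eps^{\theta/20-C}$.

For (b), take a quadruple for which the conclusion fails and choose geodesic galleries from $u$ to $v$ and from $u'$ to $v'$. Their images in $S$ are more than $\ell_1+\ell'+1$ apart. By Lemma~\ref{lem_sep} the set $\mathcal S$ of regions met by both satisfies the hypothesis of Lemma~\ref{lem_prob}. Condition on all colours along the second gallery. This fixes $\omega(u',v')$, and the colours outside $\mathcal S$ which we have fixed do not affect $\omega(u,v)$. So the probability of a violation is at most $\eps^{\ell_1/8-10c_1\theta-C}\leq\eps^{\theta-C}$.

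For (c), the elements conjugating a given $a\neq1$ to a given $b$ form at most one coset of the centraliser of $a$. This centraliser is infinite cyclic or of bounded order, and positive stable lengths in $H$ are bounded away from zero. So the coset has at most $CT$ elements satisfying (\ref{eq_lip}), and a violation has probability at most $CT\eps^{\theta-C}$.

Up to the action of $\Pi$ there are at most $(7e^{C_0})^T$ pairs at distance at most $T$. The total probability of failure is thus at most $CT(49e^{2C_0}\eps^{\eta/20})^T$. This tends to zero by (\ref{eq_n}), which proves the claim.

Fix such a colouring. After rescaling both metrics by $\theta^{-1}$, property (a) and (\ref{eq_lip}) say that $f$ sends geodesics to $\eta^{-1}$-local $(100,1)$-quasi-geodesics in a $1$-hyperbolic space. For small $\eta$ it follows that $f$ is a $(c_0,c_0\theta)$-quasi-isometric embedding, with $c_0$ absolute. In particular $\phi$ is injective, and $Y=f(W)$ is $\theta'$-quasiconvex for some $\theta\leq\theta'=O(\theta)$. By Lemma~\ref{lem_embed} non-trivial elements of $\Pi$ move every chamber by more than $T$. Projecting to $Y$, we see that non-trivial elements of $A$ move every point by at least $T/c_0-O(\theta)$.

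Now suppose that the $100\theta'$-neighbourhoods of $Y$ and $hY$ meet in diameter greater than $c_3\theta$. We show that $h\in A$. By the Morse lemma there is a constant $c_1$, depending only on $c_0$, for which the following holds once $c_3$ is large. There is a geodesic gallery of length $\ell_1+\ell_2$, each chamber $x$ of which has a partner $x'\in W$ with
\begin{displaymath}
d(f(x),hf(x'))\leq c_1\theta.
\end{displaymath}
Let $u$ and $z$ be its chambers in positions $0$ and $\ell_2$, and apply (b) to the segments of length $\ell_1$ which start at them. We obtain $\pi,\pi'\in\Pi$ with $d(u,\pi u')$ and $d(z,\pi'z')$ bounded by a multiple of $\theta$ depending only on $c_0$ and $c_1$. Since $d(u,z)$ and $d(u',z')$ are $O(\theta)$, we have $d(\pi u',\pi'u')<T$ and so $\pi=\pi'$. Therefore $h\phi(\pi)^{-1}$ moves both $f(u)$ and $f(z)$ by at most $c_2\theta$, where $c_2$ depends only on $c_0$ and $c_1$. By (c) this element is trivial, so $h\in A$.

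Thus $A$ is the full stabiliser of $Y$ and we may take $\Delta=c_3\theta$ in Theorem~\ref{thm_sc}. For small $\eta$ we have $T/c_0-O(\theta)\geq\kappa(\theta'+\Delta)$, so $A$ defines a filling.
\end{proof}

\section{A torsion quotient with rationally acyclic kernel}\label{sec_kernel}
We now pass to a limit. Call a quotient $H=H_0/K$ \emph{admissible} if it is infinite and clean, $H_q(K)=0$ for $q\geq2$, and $M=H_1(K)$ is a finite direct sum of modules induced from finite subgroups of $H$. The group $H_0$ itself is admissible, with $M=0$.

\begin{lem}\label{lem_step}
Let $H=H_0/K$ be admissible. For a filling $\bar H=H_0/\bar K$ of $H$ write $\bar M=\ZZ\bar H\otimes_{\ZZ H}M$. Each of the following fillings is infinite and clean.
\begin{itemize}
\item[$(1)$] For a filling as in Example~\ref{ex_onto}, $H_1(\bar K)$ is the direct sum of $\bar M$ and one free module of rank one for each relator.
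\item[$(2)$] If $\langle g\rangle$ is a maximal infinite cyclic subgroup and $p$ is a large prime, then $\langle g^p\rangle$ defines a filling in which $g$ has order $p$, and
\begin{displaymath}
H_1(\bar K)\cong\bar M\oplus\ZZ\bar H/\ZZ\bar H(1-g).
\end{displaymath}
\item[$(3)$] For each $z\in M$ there is a filling for which $H_1(\bar K)$ is the direct sum of $\bar M/\ZZ\bar Hz$ and a finitely generated free module.
\end{itemize}
In all cases $H_q(\bar K)=0$ for $q\geq2$, provided in $(3)$ that $z\in\bar M$ has zero annihilator.
\end{lem}
\begin{proof}
The group $H$ has property (T), so any filling is infinite, and it is clean by Lemma~\ref{lem_clean}. The kernel $N=\bar K/K$ is torsion-free, so $H_q(N;M)=0$ for $q>0$. The Hochschild--Serre spectral sequence therefore gives $H_q(\bar K)\cong H_q(N)=0$ for $q\geq3$, together with an exact sequence of $\bar H$-modules
\begin{displaymath}
0\to H_2(\bar K)\to H_2(N)\stackrel{\partial}{\to}\bar M\to H_1(\bar K)\to H_1(N)\to0.
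\end{displaymath}
Statement (1) now follows from (\ref{eq_CL}). In (2) the filling exists by Example~\ref{ex_deep}. The sequence splits because, if $\tilde g\in H_0$ lifts $g$, the class of $\tilde g^p$ in $H_1(\bar K)$ is fixed by $g$.

For (3), Proposition~\ref{prop_H0}(1) lets us represent $z$ by a word $r$ in $R_1$ and $R_2$. Use the filling of Theorem~\ref{thm_surface}. Then $H_1(N)$ is finitely generated and free, and $H_2(N)$ is free on the fundamental class of the surface. Up to sign, $\partial$ sends this class to the product of the commutators of lifts of standard generators. This is a translate of $\pm z$, and the statement follows.
\end{proof}

\begin{thm}\label{thm_kernel}
There is an infinite simple torsion quotient $G=H_0/K$, all of whose proper subgroups are finite, such that $H_q(K)=0$ for $q\geq2$ and
\begin{displaymath}
H_1(K)\cong\bigoplus_p\ZZ G\otimes_{\ZZ C_p}\big(\ZZ[\zeta_p,1/p]/\ZZ[\zeta_p]\big).
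\end{displaymath}
Here $p$ runs through a set of primes, and $C_p\leq G$ is cyclic of order $p$ with a generator acting as the primitive $p$th root of unity $\zeta_p$.
\end{thm}
\begin{proof}
We construct a sequence of admissible quotients $H_i=H_0/K_i$. At each stage $H_1(K_i)$ comes with a decomposition into free summands of rank one and summands $\ZZ H_i/\ZZ H_i(1-g)^k$, with $g$ of prime order. There are four kinds of task.
\begin{itemize}
\item[(i)] Given an element of $H_0$ whose current image has infinite order, apply Lemma~\ref{lem_step}(2) to the maximal cyclic subgroup containing it. We use a prime which has not been used before.
\item[(ii)] Given a finitely generated subgroup of $H_0$ whose current image is non-elementary, make it surjective using Lemma~\ref{lem_step}(1).
\item[(iii)] Given one of the free summands, apply Lemma~\ref{lem_step}(3) to its generator.
\item[(iv)] Given a summand $\ZZ H_i/\ZZ H_i(1-g)^k$, with generator $x$, create a free generator $y$ using Lemma~\ref{lem_step}(1). Then apply Lemma~\ref{lem_step}(3) to $z=x-(1-g)y$.
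\end{itemize}
In (iv) the annihilator of $z$ consists of the left multiples of $(1-g)^k$ which annihilate $1-g$. It is zero because $\QQ\langle g\rangle$ is a product of fields. The effect of (iv) is to replace the given summand by the one with exponent $k+1$, generated by $y$, with $x\mapsto(1-g)y$, and to add some free summands. So all four tasks preserve admissibility and the form of the decomposition.

Each task creates finitely many summands. We can therefore schedule the tasks so that every element and every finitely generated subgroup of $H_0$ is treated, every free summand is eventually removed, and every summand created by (i) undergoes (iv) infinitely often. Let $K=\bigcup_iK_i$ and $G=H_0/K$.

Homology commutes with directed unions, so $H_q(K)=0$ for $q\geq2$ and the free summands contribute nothing to $H_1(K)$. The summand attached to $C_p=\langle g\rangle$ contributes the module induced from
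\begin{displaymath}
\varinjlim_k\ZZ C_p/(1-g)^k\cong\operatorname{coker}\big(\ZZ C_p\to\ZZ C_p[(1-g)^{-1}]\big)\cong\ZZ[\zeta_p,1/p]/\ZZ[\zeta_p],
\end{displaymath}
where the transition maps are multiplication by $1-g$. This proves the formula.

The group $G$ is torsion by (i). It is infinite, as otherwise it would be finitely presented and hence equal to some $H_i$. An infinite finitely generated subgroup of $G$ comes from one which is non-elementary at every stage, so by (ii) it is all of $G$.

Finally, any finite subgroup of $G$ lifts to some $H_i$. By Lemma~\ref{lem_clean} the members of the list of $H_i$ remain on all later lists. Serre's theorem then shows that each non-trivial finite subgroup of $G$ lies in a largest finite subgroup, which contains its normaliser. So $G$ has no infinite locally finite subgroup and no non-trivial finite normal subgroup. Hence its proper subgroups are finite and it is simple.
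\end{proof}

\subsection{An application: the homological Burnside problem}
It remains to read off the finiteness properties.

\begin{thm}\label{thm_main}
Every torsion-free non-elementary hyperbolic group $\Lambda$ has an infinite simple quotient $G$ such that:
\begin{itemize}
\item[$(1)$] $G$ is a torsion group, and all of its proper subgroups are finite;
\item[$(2)$] $G$ is of type $\FP_\infty$ over every field;
\item[$(3)$] $G$ is of type $\FP$ over $\QQ$, and $\cd_\QQ G\leq \max(2,\cd\Lambda)$.
\end{itemize}
\end{thm}
\begin{proof}
Take $H_0$ from Proposition~\ref{prop_H0} and $G$ from Theorem~\ref{thm_kernel}, so that (1) holds. Let $k$ be a field. Since $H_0$ is hyperbolic, $k$ has a resolution $F_*$ by finitely generated free $kH_0$-modules. Then $kG\otimes_{kH_0}F_*$ is a complex of finitely generated free $kG$-modules with homology $H_*(K;k)$.

The group $H_1(K)$ is torsion and divisible, so $H_1(K;k)=0$. By the universal coefficient theorem the only possible homology in positive degrees is $H_2(K;k)=\operatorname{Tor}(H_1(K),k)$. This vanishes unless the characteristic of $k$ is one of the primes $p$ in Theorem~\ref{thm_kernel}, in which case
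\begin{displaymath}
H_2(K;k)\cong kG\otimes_{kC_p}(k\otimes\ZZ[\zeta_p]).
\end{displaymath}
This module is induced from a finite dimensional module over a finite group, so it has a resolution $F'_*$ by finitely generated free modules. Choose a chain map $F'_{*-2}\to kG\otimes_{kH_0}F_*$ inducing an isomorphism on $H_2$. Its cone is a resolution of $k$ by finitely generated free $kG$-modules, which proves (2).

For $k=\QQ$ we may instead take $F_*$ to be a resolution by finitely generated projectives of length at most $\max(2,\cd\Lambda)$. As $K$ is $\QQ$-acyclic, $\QQ G\otimes_{\QQ H_0}F_*$ is again a resolution of $\QQ$, which proves (3).
\end{proof}

Taking $\Lambda$ to be free of rank two gives a two-generator example with $\cd_\QQ G\leq2$. This is best possible, since a finitely generated group of rational cohomological dimension at most one is virtually free \cite{Du}.

\appendix
\section{A digression on expanders and theta graphs}
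Here we prove the estimate used in Section~\ref{sec_complex}. The method, which deduces a global spectral gap from local ones, goes back to Garland. The following lemma is a variant of an argument of Dymara and Januszkiewicz \cite{DJ}.

\begin{lem}\label{lem_proj}
Let $q_1,q_2,q_3$ be orthogonal projections on a Hilbert space with no non-zero common fixed vector, and let $q_{ij}$ be the projection onto $\operatorname{im}q_i\cap\operatorname{im}q_j$. If $\|q_iq_j-q_{ij}\|\leq\lambda\leq1/100$ for $i\neq j$, then $\|q_1q_2q_3\|\leq300\lambda$.
\end{lem}
\begin{proof}
Put $\delta(v)=\max_i\|v-q_iv\|$ and $Q=q_1q_2q_3$. We have $\delta(q_iv)\leq2\delta(v)$ and $\|Qv-v\|\leq3\delta(v)$. From $\|v-q_{ij}v\|\leq2\delta(v)+\lambda\|v-q_{ij}v\|$ we obtain
\begin{displaymath}
\|[q_i,q_j]v\|\leq2\lambda\|v-q_{ij}v\|\leq8\lambda\delta(v).
\end{displaymath}
Commuting $1-q_i$ past the factors of $Q$ now gives $\delta(Qv)\leq48\lambda\delta(v)$. So $Q^kv$ converges to a common fixed vector, which is zero. Hence $\|Qv\|\leq3\sum_{k\geq1}(48\lambda)^k\|v\|\leq300\lambda\|v\|$.
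\end{proof}

\begin{lem}\label{lem_LPS}
For arbitrarily large $n$, the theta graph with $n$ edges has connected regular covers of odd degree and arbitrarily large girth whose normalised second singular value is at most $22/\sqrt n$.
\end{lem}
\begin{proof}
Let $p\equiv1\pmod4$ be a large prime. The Lubotzky--Phillips--Sarnak construction \cite{LPS}, \cite[\S\S7.3--7.4]{Lu} gives a symmetric set of $p+1$ elements of $\mathrm{PGL}_2(\ZZ_5)$ with the following property. The Cayley graphs of the groups they generate modulo $5^k$ have girth tending to infinity, and all of their eigenvalues other than $\pm(p+1)$ are at most $2\sqrt p$ in absolute value.

Choose $g\in\mathrm{PGL}_2(\FF_5)$ which is the image of $n\geq(p+1)/120$ of the generators. The edges leading from the fibre over $1$ to the fibre over $g$ define a regular cover of the theta graph, whose deck group is a $5$-group. (If $g=1$ we take two copies of the fibre.) A function of mean zero on a fibre is orthogonal to the eigenfunctions for $\pm(p+1)$, as these are constant on fibres. So the second singular value is at most $2\sqrt p/n\leq22/\sqrt n$. In particular the cover is connected.
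\end{proof}

For such an $n$ choose a prime $s$ with $n\leq s\leq2n$, and let $P=\{1,\ldots,n\}\times\FF_s$. The \emph{lines} are the graphs of the affine functions $i\mapsto ai+b$. Each has $n$ points and any two share at most one. Two points lie on $s$, $0$, or $1$ common lines according as they are equal, distinct in one column, or in different columns. It follows that the normalised second singular value of the incidence graph is $1/\sqrt n$. Collapsing one edge, we regard the $t_d$ as generators of $\pi_1\Theta(P)$.

\begin{prop}\label{prop_gap}
Let $n$ be large, and for each line $l$ choose a cover of $\Theta(l)$ as in Lemma~\ref{lem_LPS}. Let $\pi$ be a unitary representation of $\pi_1\Theta(P)$ which is trivial on the fundamental groups of these covers and has no non-zero invariant vector. Then
\begin{displaymath}
\Big\|\frac1{|P|}\sum_{d\in P}\pi(t_d)\Big\|\leq\eps=\frac{6600}{\sqrt n}.
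\end{displaymath}
\end{prop}
\begin{proof}
Consider the functions from the set of flags $(d,l)$, with $d\in l$, to the space of $\pi$, with the inner product given by the uniform probability measure. Let $U$ be multiplication by $\pi(t_d)$. Let $q_1$ average over $d$ for fixed $l$, let $q_2$ average over $l$ for fixed $d$, and put $q_3=Uq_1U^{-1}$.

The hypotheses of Lemma~\ref{lem_proj} hold with $\lambda=22/\sqrt n$. For $(q_1,q_2)$ this is the bound for the incidence graph, and the same bound applies to $(q_3,q_2)$ because $U$ commutes with $q_2$. For $(q_1,q_3)$ it follows, one line at a time, from Lemma~\ref{lem_LPS}, since $\pi_1\Theta(l)$ acts through the deck group of its cover. A common fixed vector is a constant $v$ for which $\pi(t_d)^{-1}v$ is also constant, so it is invariant and hence zero.

For constant functions $v$ and $w$ we now have
\begin{displaymath}
\Big\langle v,\frac1{|P|}\sum_d\pi(t_d)w\Big\rangle=\langle v,Uw\rangle=\langle v,q_1q_2q_3Uw\rangle,
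\end{displaymath}
and the result follows from Lemma~\ref{lem_proj}.
\end{proof}

\begin{thebibliography}{DGO}
\bibitem[AD]{AD} G. Arzhantseva and T. Delzant, \emph{Examples of random groups}, preprint, 2008.
\bibitem[BM]{BM} L. Bartholdi and R. Mikhailov, \emph{Every countable group embeds in a group of type $\FP_n$}, arXiv:2609.37562.
\bibitem[BB]{BB} M. Bestvina and N. Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. \textbf{129} (1997).
\bibitem[Bo]{Bo} M. Bourdon, \emph{Immeubles hyperboliques, dimension conforme et rigidit\'e de Mostow}, Geom. Funct. Anal. \textbf{7} (1997).
\bibitem[BL]{BL} T. Brown and I. J. Leary, \emph{Groups of type $\FP$ via graphical small cancellation}, arXiv:2004.04550.
\bibitem[CDP]{CDP} M. Coornaert, T. Delzant, and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.
\bibitem[Co]{Co} R. Coulon, \emph{On the geometry of Burnside quotients of torsion free hyperbolic groups}, Internat. J. Algebra Comput. \textbf{24} (2014).
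\bibitem[DGO]{DGO} F. Dahmani, V. Guirardel, and D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. \textbf{245} (2017).
\bibitem[DG]{DG} T. Delzant and M. Gromov, \emph{Courbure m\'esoscopique et th\'eorie de la toute petite simplification}, J. Topol. \textbf{1} (2008).
\bibitem[Du]{Du} M. J. Dunwoody, \emph{Accessibility and groups of cohomological dimension one}, Proc. London Math. Soc. \textbf{38} (1979).
\bibitem[DJ]{DJ} J. Dymara and T. Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. \textbf{150} (2002).
\bibitem[FS]{FS} F. Fournier-Facio and R. Sauer, \emph{Kazhdan groups of dimension $16$ with prescribed second $\ell^2$-Betti number}, arXiv:2601.00074.
\bibitem[Gri]{Gri} R. I. Grigorchuk, \emph{On the system of defining relations and the Schur multiplier of periodic groups generated by finite automata}, Groups St Andrews 1997 in Bath I, Cambridge Univ. Press, 1999.
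\bibitem[Gr]{Gr} M. Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. \textbf{13} (2003).
\bibitem[Hu]{Hu} J. Huebschmann, \emph{Cohomology theory of aspherical groups and of small cancellation groups}, J. Pure Appl. Algebra \textbf{14} (1979).
\bibitem[Kr]{Kr} P. H. Kropholler, \emph{On groups of type $(\FP)_\infty$}, J. Pure Appl. Algebra \textbf{90} (1993).
\bibitem[Le]{Le} I. J. Leary, \emph{Uncountably many groups of type $\FP$}, Proc. London Math. Soc. \textbf{117} (2018).
\bibitem[Lu]{Lu} A. Lubotzky, \emph{Discrete groups, expanding graphs and invariant measures}, Birkh\"auser, 1994.
\bibitem[LPS]{LPS} A. Lubotzky, R. Phillips, and P. Sarnak, \emph{Ramanujan graphs}, Combinatorica \textbf{8} (1988).
\bibitem[Ol91]{Ol91} A. Yu. Olshanskii, \emph{Geometry of defining relations in groups}, Kluwer, 1991.
\bibitem[Ol93]{Ol93} A. Yu. Olshanskii, \emph{On residualing homomorphisms and $G$-subgroups of hyperbolic groups}, Internat. J. Algebra Comput. \textbf{3} (1993).
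\bibitem[OAI]{OAI} OpenAI, \emph{A universal group of type $\mathrm F_\infty$}, preprint, 2026, \url{github.com/openai/math}.
\bibitem[PS]{PS} N. Petrosyan and B. Sun, \emph{Cohomology of group theoretic Dehn fillings II}, Adv. Math. \textbf{437} (2024).
\end{thebibliography}

\end{document}
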